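# Newman's conjecture for every modulus coprime to 6

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1960 Newman conjectured that the partition function $p(n)$ lies in every residue class modulo every positive integer $M$ infinitely often. We prove this for every $M$ coprime to $6$. All residue classes already occur along the single sequence $n=(23m^2+1)/24$.

## 1. Introduction

**Conjecture** (Newman [N]). For all integers $M\ge1$ and $r$, there are infinitely many $n$ with $p(n)\equiv r \pmod M$.

### Previous results

Newman, Kolberg, Atkin and Kløve settled several small moduli, including $2,5,7,13$; see [CL] for the history. Ono [O] treated the primes $5\le M<1000$. Ahlgren [A] and Bruinier–Ono [BO] gave sufficient criteria. Ahlgren and Boylan proved the conjecture for every prime $\ell\ge5$ [AB1], and then for every power of such a prime [AB2].

For moduli with several prime factors, the best result is due to Choi and Lee [CL]. For each fixed $d$, they prove the conjecture for a subset of relative density one of the integers with exactly $d$ prime divisors. This allows infinitely many exceptions for each $d\ge 2$, and it does not give a set of moduli of positive density.

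In these works a nonzero class is shown to contain $\gg\sqrt X/\log X$ of the values $p(n)$, $n\le X$. Chen [Ch] gained powers of $\log\log X$ for prime power moduli. Stronger bounds are known for the zero class [A] and for $M=2$ (Wang [Wa]).

### New results

**Theorem A.** *Let $M$ be a positive integer coprime to $6$. There is $\kappa=\kappa(M)>0$ such that, for every integer $r$ and all large $Y$,*
$$\#\Big\{m\le Y:\ (m,6)=1,\ \ p\Big(\frac{23m^2+1}{24}\Big)\equiv r \pmod M\Big\}\gg_M \frac{Y}{(\log Y)^{1-\kappa}} .$$
*In particular, Newman's conjecture holds for $M$, and each class modulo $M$ contains $p(n)$ for $\gg_M\sqrt X/(\log X)^{1-\kappa}$ integers $n\le X$.*

The main ingredient is a nonvanishing theorem with no exceptional primes.

**Theorem B.** *Let $\ell\ge5$ be a prime with $\left(\frac{-23}{\ell}\right)=1$, and let $k\ge1$. There is an $m$ coprime to $6\ell$ such that*
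$$p\Big(\frac{23\,\ell^{2k}m^2+1}{24}\Big)\not\equiv0\pmod \ell .$$

We prove nothing new for moduli divisible by $2$ or $3$.

### Method

Our proof resembles the two-step argument that Ahlgren and Beckwith [ABe] used to show that congruences $p(\ell Qn+\beta)\equiv0\pmod\ell$ are scarce. The values $p(n)$ with $\left(\frac{1-24n}{\ell}\right)\neq1$ are, modulo $\ell$, coefficients of level one cusp forms of half-integral weight. They first use the small weight, through a theorem of Dicks, to show that these forms are nonzero on infinitely many square classes. They then use the independence of the resulting quadratic conditions on auxiliary primes $Q$.

For a composite modulus our two steps are as follows.

1. We need *one* square class on which the forms are nonzero for all $\ell\mid M$. We use the class of $23$. Its partition values are encoded by a meromorphic form of weight $4$ (§3). If they vanished modulo $\ell$, this form would vanish at every supersingular point, and it has too few zeros for that (§4).
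2. We need independence of whole Galois representations, not only of quadratic characters. The fields attached to different $\ell$ turn out to be linearly disjoint (§5). We can therefore adjust $p(n)$ at one prime without disturbing the others (§6).

## 2. Preliminaries

Put $q=e^{2\pi i\tau}$ and $\theta=q\,\frac{d}{dq}$. The symbols $\eta,\Delta,E_k,j$ have their usual meanings, and $M_k=M_k(\mathrm{SL}_2(\mathbb Z))$. The letters $\ell$ and $Q$ denote primes $\ge5$. Let
$$\psi=\Big(\frac{12}{\cdot}\Big),\qquad \chi=\Big(\frac{-23}{\cdot}\Big)=\Big(\frac{\cdot}{23}\Big).$$
Note that $\chi(2)=\chi(3)=1$. Write
$$\frac1\eta=\sum_n a(n)q^{n/24},\qquad a(n)=p\Big(\frac{n+1}{24}\Big),\qquad b(m)=\psi(m)\,a(23m^2).$$
Thus $b(1)=1$, and $b(m)=0$ if $(m,6)>1$.

### 2.1 Hecke operators

Let $f=\sum a_f(n)q^{n/24}$ be a weakly holomorphic form of weight $\lambda+\frac12$ on $\mathrm{SL}_2(\mathbb Z)$ with the multiplier of $\eta^\nu$, where $(\nu,6)=1$. Let $T_Q$ be $\psi(Q)$ times the usual Hecke operator of index $Q^2$:
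$$a_{f|T_Q}(n)=\psi(Q)a_f(Q^2n)+\Big(\frac{(-1)^\lambda n}{Q}\Big)Q^{\lambda-1}a_f(n)+\psi(Q)Q^{2\lambda-1}a_f(n/Q^2).\tag{2.1}$$
These operators commute and preserve the weight and multiplier. Define $T_m$ for $(m,6)=1$ by multiplicativity and
$$T_{Q^{k+1}}=T_QT_{Q^k}-Q^{2\lambda-1}T_{Q^{k-1}},\qquad T_1=1,\quad T_{Q^{-1}}=0.\tag{2.2}$$
If $Q^2\nmid n$, induction on $k$ gives
$$\psi(Q^k)a_f(nQ^{2k})=a_{f|T_{Q^k}}(n)-\Big(\frac{(-1)^\lambda n}{Q}\Big)Q^{\lambda-1}a_{f|T_{Q^{k-1}}}(n).\tag{2.3}$$
Hence, for squarefree $t$ and $(m,6)=1$,
$$a_{f|T_m}(t)=\sum_{d\mid m}\Big(\frac{(-1)^\lambda t}{d}\Big)d^{\lambda-1}\psi(m/d)\,a_f(tm^2/d^2).\tag{2.4}$$

We use the following theorem.

**Yang's theorem** [Y1, Theorem 1]. *Let $0<\nu<24$ with $(\nu,6)=1$, let $s\geq 0$ be even, and suppose $\lambda=s+\frac{\nu-1}2\ge2$. Then $\eta^\nu M_s$ has a basis $\{f_\Phi\}$ with $f_\Phi|T_m=a_\Phi(m)f_\Phi$ for $(m,6)=1$. Here $\Phi=\sum a_\Phi(n)q^n$ runs over the normalized newforms of weight $2\lambda$ on $\Gamma_0(6)$ with*
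$$a_\Phi(2)=\Big(\frac8\nu\Big)2^{\lambda-1},\qquad a_\Phi(3)=\Big(\frac{12}\nu\Big)3^{\lambda-1}.\tag{2.5}$$

### 2.2 Cusp forms attached to $p(n)$

**Lemma 2.1.**

(a) *Let $\ell\ge13$, and let $0<\nu<24$ satisfy $\nu\equiv-\ell\pmod{24}$. There is a form $g_\ell\in\eta^\nu M_s$ with integer coefficients and $\lambda=\frac{\ell-3}2$ such that $a_{g_\ell}(n)\equiv a(\ell n)\pmod\ell$ for all $n$.*

(b) *Let $\ell\ge5$ and $e\ge1$. For some even $s$ there is a form $f\in\eta^{23}M_s$ with integer coefficients such that $a_f(n)\equiv a(n)\pmod{\ell^e}$ whenever $\left(\frac{-n}\ell\right)\ne1$.*

*Proof.* Part (a) is known; see [AB1] and [AAT]. Part (b) is a prime power version of the forms used in [ABe], and we include the proof.

Let $\Pi$ delete the terms $q^{n/24}$ with $\left(\frac{-n}\ell\right)=1$. Take an even $i\ge e$ and put $\delta=(\ell^i-1)/24$. Then $1/\eta=\Delta^\delta\eta^{-\ell^i}$ and $\eta^{-\ell^i}\equiv\eta(\ell\tau)^{-\ell^{i-1}}\pmod{\ell^e}$. The last series involves only terms $q^{n/24}$ with $\ell\mid n$. Therefore
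$$\Pi(1/\eta)\equiv\Pi(\Delta^\delta)\,\eta^{-\ell^i}\pmod{\ell^e}.$$

Modulo $\ell^e$ we have $\Pi\equiv1-\frac12(\Xi+\Xi^2)$, where $\Xi=(-24\theta)^{\varphi(\ell^e)/2}$. By Serre [S, Théorème 5], if $h\in M_k$ is $\ell$-integral, then $\theta h$ is congruent modulo $\ell^e$ to an $\ell$-integral form of weight $\equiv k+2\pmod{\varphi(\ell^e)}$. Multiplying by powers of $E_{\ell-1}^{\ell^{e-1}}\equiv1$ to equalize weights, we get $\Pi(\Delta^\delta)\equiv h\pmod{\ell^e}$ for an $\ell$-integral level one form $h$ of large weight.

Since $\Pi(1/\eta)=O(q^{23/24})$, we have $h\equiv O(q^{\delta+1})$. Expand $h$ in the triangular basis of monomials in $\Delta,E_4,E_6$. This shows that $h\equiv\Delta^{\delta+1}h_1$ for a level one form $h_1$ with integer coefficients. Take $f=\eta^{23}h_1$. ∎

### 2.3 Forms modulo $\ell$ on $\Gamma_0(6)$

Since $\Gamma_0(6)=\pm\Gamma_1(6)$, the geometric theory for $\Gamma_1(6)$ applies in even weight; see [G, §§1–4]. The modular curve has genus $0$ and no elliptic points, and its Hodge bundle has degree $1$. We use the following standard facts for even $k\ge2$.

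* $M_k(\Gamma_0(6))$ has dimension $k+1$ and a basis with integer coefficients. A nonzero form of weight $k$ modulo $\ell$ has exactly $k$ zeros, counted with multiplicity.
* The Hasse invariant $\mathrm{Ha}$ has weight $\ell-1$ and $q$-expansion $1$. Its zeros are simple and are the supersingular points. So there are $\ell-1$ supersingular points.
* Let $w(G)$ be the least weight of a form with the same nonzero $q$-expansion as $G$ modulo $\ell$. It is congruent modulo $\ell-1$ to the weight of $G$.
* $\theta$ sends forms of weight $k$ to cusp forms of weight $k+\ell+1$. If $\ell\nmid w(G)$, then $\theta G\ne0$ and $w(\theta G)=w(G)+\ell+1$. If $\ell\mid w(G)$ and $\theta G\neq 0$, then $w(\theta G)<w(G)+\ell+1$.
* The operator $U_\ell:\sum c_nq^n\mapsto\sum c_{\ell n}q^n$ preserves the cusp forms of weight $k$ modulo $\ell$.

## 3. A generating function for the square class of 23

Define
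$$c(n)=\sum_{d\mid n}\chi(d)\,d\,(n/d)^3\,b(n/d),\qquad F=\sum_{n\ge1}c(n)q^n=q+2q^2+3q^3+4q^4-196880q^5+\cdots .$$

**Proposition 3.1.** *Let $K(z,w)=\dfrac{(\theta j)(z)\,(\theta j)(w)}{(j(z)-j(w))^2}$. Then*
$$F(\tau)=K(2\tau,3\tau)-K(\tau,6\tau).$$
*This is a meromorphic modular form of weight $4$ on $\Gamma_0(6)$ that vanishes at every cusp. Modulo $\Gamma_0(6)$ it has at most $12$ poles. They have order at most $2$ and lie at points of $\mathbb Q(\sqrt{-23})$.*

The form $F$ is a Shimura lift of the kind constructed by Borcherds [B2]. We give a direct proof, combining Zagier's duality argument [Z] with Selberg's method for lifting a product with a theta function [Ci].

*Proof.* **Step 1: duality.** Let $g=-\eta\,\theta j=q^{-23/24}-q^{1/24}+\cdots$, which has weight $5/2$. For $h$ of weight $-1/2$ with the multiplier of $1/\eta$, put
$$\langle h,g\rangle=\sum_{n>0}a_h(-n)a_g(n),$$
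a finite sum. Formula (2.1), with $\lambda=-1$ and $\lambda=2$, gives $\langle h|T_Q,g\rangle=Q^{-3}\langle h,g|T_Q\rangle$, and this holds for any series in place of $g$. By (2.2), $\langle h|T_m,g\rangle=m^{-3}\langle h,g|T_m\rangle$.

The product $hg$ is weakly holomorphic of weight $2$ and level one, so its constant term vanishes. That is, $a_h(23)=-\langle h,g\rangle$. Taking $h=\eta^{-1}|T_m$ gives
$$m^3a_{\eta^{-1}|T_m}(23)=-a_{g|T_m}(1).$$
By (2.4), this says that for $(m,6)=1$,
$$c(m)=-\sum_{d\mid m}d\,\psi(m/d)\,a_g(m^2/d^2).\tag{3.1}$$
Replacing $m$ by $2m$ or $3m$ multiplies both sides by $2$ or $3$ respectively. So (3.1) holds for all $m\geq 1$.

**Step 2: the identity.** Write $-\theta j=\sum J_nq^n$, so that $J_{-1}=1$ and $J_0=0$. Put $x=e^{2\pi iz}$ and $y=e^{2\pi iw}$. The Koike–Norton–Zagier product formula (see [B1]) reads
$$j(z)-j(w)=(x^{-1}-y^{-1})\prod_{u,v\ge1}(1-x^uy^v)^{-J_{uv}/(uv)}.$$
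We have $K=(x\partial_x)(y\partial_y)\log(j(z)-j(w))$. So when $\operatorname{Im}w>\operatorname{Im}z$ and both are large,
$$K(z,w)=\sum_{d\ge1}d\sum_{u\in\mathbb Z,\ v\ge1}J_{uv}\,x^{du}y^{dv}.$$
It follows that $K(\tau,6\tau)-K(2\tau,3\tau)=\sum_{d,m\ge1}d\,I(m)q^{dm}$, where
$$I(m)=\sum_{u+6v=m}J_{uv}-\sum_{2u+3v=m}J_{uv}.$$
Here $(u,v)$ may run over $\mathbb Z^2$, because the terms with $v\le0$ vanish.

Put $s=u-6v$ in the first sum and $s=2u-3v$ in the second. In both cases $m^2-s^2=24uv$, and we obtain
$$I(m)=\sum_{s\equiv m\ (12)}J_{(m^2-s^2)/24}-\sum_{s\equiv7m\ (12)}J_{(m^2-s^2)/24}.$$
If $(m,6)>1$, then $7m\equiv\pm m\pmod{12}$ and $I(m)=0$. Otherwise the expansion $\eta=\sum_{s\ge1}\psi(s)q^{s^2/24}$ gives $I(m)=\psi(m)a_g(m^2)$. Comparison with (3.1) proves the identity. Since $K$ has weight $2$ in each variable, $F$ has weight $4$ on $\Gamma_0(6)$.

**Step 3: cusps.** With $j_d=j(d\tau)$, the differential $F\,(d\tau)^2$ is a constant multiple of
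$$\frac{dj_2\,dj_3}{(j_2-j_3)^2}-\frac{dj_1\,dj_6}{(j_1-j_6)^2}.$$
Each of the Atkin–Lehner involutions $W_2,W_3$ interchanges $\{j_1,j_6\}$ with $\{j_2,j_3\}$, and so sends $F$ to $-F$. The group they generate is transitive on the cusps. As $F$ vanishes at $\infty$, it vanishes at every cusp.

**Step 4: poles.** Near a point $(z_0,w_0)$, the function $j(z)-j(w)$ is a unit times $\prod\big(\frac{\alpha z+\beta}{\gamma z+\delta}-w\big)$. The product is over the elements of $\mathrm{PSL}_2(\mathbb Z)$ that send $z_0$ to $w_0$. Hence, near that point,
$$(2\pi i)^2K(z,w)=\sum\big(w(\gamma z+\delta)-\alpha z-\beta\big)^{-2}+\text{(holomorphic)}.$$

Fix $\tau_0$ in the upper half-plane. Consider pairs $(Z,s)$, where $s\in\mathbb Z$ and $Z=A\tau^2+B\tau+C\in\mathbb Z[\tau]$, such that
$$A>0,\qquad 6\mid A,\qquad Z(\tau_0)=0,\qquad B^2-4AC=s^2-24 .$$
In both specializations below $\gamma\ne0$, and we normalize $\gamma>0$.

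* For $(z,w)=(\tau,6\tau)$, the terms are $Z^{-2}$ with $Z=6\gamma\tau^2+(6\delta-\alpha)\tau-\beta$. Setting $s=6\delta+\alpha$ identifies the matrices with the pairs satisfying $s\equiv-B\pmod{12}$.
* For $(z,w)=(2\tau,3\tau)$, the terms are $Z^{-2}$ with $Z=6\gamma\tau^2+(3\delta-2\alpha)\tau-\beta$. Setting $s=3\delta+2\alpha$ identifies the matrices with the pairs satisfying $s\equiv5B\pmod{12}$.

If $2\mid B$, the two congruences coincide. If $3\mid B$, they are interchanged by $s\mapsto-s$. In either case the terms cancel in $F$. In the remaining case $(s,6)=1$ and $s^2<24$, so $Z$ has discriminant $-23$.

There are three $\mathrm{SL}_2(\mathbb Z)$-classes of positive definite forms of discriminant $-23$. Each such form has four zeros in $\mathbb P^1(\mathbb Z/6\mathbb Z)$, because $\chi(2)=\chi(3)=1$. So there are $12$ classes under $\Gamma_0(6)$ with $6\mid A$. ∎

## 4. Proof of Theorem B

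Throughout this section $\chi(\ell)=1$. Then $\ell=13$ or $\ell\ge29$.

**Proposition 4.1.** *There is an $m$ with $b(\ell m)\not\equiv0\pmod\ell$.*

*Proof.* For $\ell=13$ we have $b(13)=p(162)=129913904637\equiv10\pmod{13}$.

Now let $\ell\ge29$, and suppose that $\ell\mid b(\ell m)$ for all $m$. Apply the weight $4$ Hecke operator $T(\ell)$, and set
$$F^*=\ell^{-3}\big(F|T(\ell)-\ell F\big)=\sum_{n\ge1}\Big(\frac{c(\ell n)-\ell c(n)}{\ell^3}+c(n/\ell)\Big)q^n .$$
Since $\chi(\ell)=1$, the terms with $\ell\mid d$ in the definition of $c(\ell n)$ add up to $\ell c(n)$. Therefore
$$\frac{c(\ell n)-\ell c(n)}{\ell^3}=\sum_{d\mid n,\ \ell\nmid d}\chi(d)\,d\,(n/d)^3\,b(\ell n/d).$$
So $F^*$ has integer coefficients, and our assumption gives
$$F^*\equiv F(\ell\tau)\equiv F^\ell\pmod\ell.\tag{4.1}$$

We now clear the poles of $F$ and $F^*$.

The space $M_{24}(\Gamma_0(6))$ has dimension $25$, so it contains some $S\ne0$ that vanishes to order at least two at each pole of $F$. Then $R=SF$ lies in $M_{28}(\Gamma_0(6))$. The equation $R=SF$ is a system of linear equations over $\mathbb Q$ in the coordinates of $(R,S)$. We may therefore choose a solution in which $S$ has coprime integer coefficients. As $F\in q+q^2\mathbb Z[[q]]$, we then have $R\in q\mathbb Z[[q]]$ and $R\not\equiv0\pmod\ell$.

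The form $F^*$ has weight $4$ on $\Gamma_0(6)$ and is holomorphic at the cusps. Its poles lie at points of $\mathbb Q(\sqrt{-23})$. Their $j$-invariants are algebraic integers. Since $\ell$ splits in $\mathbb Q(\sqrt{-23})$, Deuring's theorem [L, Ch. 13, §4] shows that these invariants are ordinary modulo every prime above $\ell$.

Let $\Psi\in\mathbb Z[x]$ be a product of sufficiently high powers of their minimal polynomials, and put $W=\Delta^{\deg\Psi}\Psi(j)$. Then $W$ and $WF^*$ are holomorphic modular forms with integer coefficients. The reduction $\overline W$ modulo $\ell$ has no supersingular zero.

By (4.1), the two sides of
$$\mathrm{Ha}^4\cdot\overline{WF^*}\cdot\overline S^{\,\ell}=\overline W\cdot\overline R^{\,\ell}$$
have the same $q$-expansion. Both have weight $28\ell+12\deg\Psi$, so they are equal as forms modulo $\ell$.

Hence $\overline R$ vanishes at all $\ell-1$ supersingular points. It also vanishes at $\infty$. But $\overline R$ is nonzero of weight $28$, so $\ell\le28$, a contradiction. ∎

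To reach higher powers of $\ell$ we use Tate's theta cycles (see [J]).

**Lemma 4.2.** *Let $G=\sum C(n)q^n$ be a nonzero cusp form modulo $\ell$ of weight $\ell-3$ on $\Gamma_0(6)$. Suppose that*
$$4C(2n)=C(n)=9C(3n)\quad\text{for all }n.\tag{4.2}$$
*Then $G|U_\ell\ne0$.*

*Proof.* Suppose $G|U_\ell=0$. Then $\theta^{\ell-1}G=G$. We have $w(G)=\ell-3$, and so
$$w(\theta G)=2\ell-2,\qquad w(\theta^2G)=3\ell-1,\qquad w(\theta^3G)=4\ell.$$
Thus $H=\theta^4G$, which is nonzero, has $w(H)=6+i(\ell-1)$ with $0\le i\le4$.

Suppose $i\ge1$. For $0\le n\le\ell-6$ we have
$$w(H)+n(\ell+1)\equiv6-i+n\not\equiv0\pmod\ell.$$
It follows that $w(G)=w(\theta^{\ell-5}H)=w(H)+(\ell-5)(\ell+1)$, which is false. So $H=\sum h_nq^n$ is a cusp form of weight $6$.

The cusp forms of weight $6$ modulo $\ell$ form a space of dimension $3$, with basis
$$\begin{aligned}
\eta(\tau)^6\eta(3\tau)^6&=q-6q^2+9q^3+4q^4+\cdots,\\
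\eta(2\tau)^6\eta(6\tau)^6&=q^2-6q^4+\cdots,\\
\eta(\tau)^4\eta(2\tau)^{-2}\eta(3\tau)^{-4}\eta(6\tau)^{14}&=q^3-4q^4+\cdots .
\end{aligned}$$
Hence $H$ is determined by $h_1,h_2,h_3$, and $h_4=4h_1-6h_2-4h_3$. On the other hand, (4.2) gives $(h_2,h_3,h_4)=(4h_1,9h_1,16h_1)$. So $72h_1=0$, and therefore $H=0$. This is a contradiction. ∎

*Proof of Theorem B.* Let $g_\ell$ be as in Lemma 2.1(a), so that $\lambda=\frac{\ell-3}{2}$. By Yang's theorem, write $g_\ell=\sum x_\Phi f_\Phi$. Put
$$G=\sum_\Phi x_\Phi\,a_{f_\Phi}(23\ell)\,\Phi=\sum_{n\ge1}C(n)q^n\in S_{\ell-3}(\Gamma_0(6)).$$
For $(m,6)=1$ we have $C(m)=a_{g_\ell|T_m}(23\ell)\in\mathbb Z$.

Since $\nu\equiv-\ell\pmod{24}$, (2.5) gives
$$C(2n)=\Big(\frac2\ell\Big)2^{(\ell-5)/2}C(n),\qquad C(3n)=\Big(\frac3\ell\Big)3^{(\ell-5)/2}C(n).$$
So $G$ has integer coefficients. By Euler's criterion, its reduction $\overline G$ satisfies (4.2).

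By (2.4), for $(m,6)=1$,
$$C(m)\equiv\psi(\ell)\sum_{d\mid m,\ \ell\nmid d}\Big(\frac{(-1)^\lambda23\ell}{d}\Big)d^{\lambda-1}\,b(\ell m/d)\pmod\ell.\tag{4.3}$$
Taking the least $m$ in Proposition 4.1 shows that $\overline G\ne0$.

The operator $U_\ell$ preserves the weight and condition (4.2). By Lemma 4.2 and induction, $\overline G|U_\ell^{k-1}\ne0$. This form has filtration $\ell-3$, so it is not killed by $\theta$. Hence $C(\ell^{k-1}n)\not\equiv0\pmod\ell$ for some $n$ coprime to $\ell$.

By (4.2) we may also take $n$ coprime to $6$. Then (4.3) gives a divisor $m$ of $n$ with $b(\ell^km)\not\equiv0\pmod\ell$. ∎

## 5. Independence of the primes dividing $M$

Theorem A for a multiple of $M$ implies Theorem A for $M$. So we assume from now on that $23\mid M$. Write $M=\prod_{\ell\in\Sigma}\ell^{e_\ell}$.

### 5.1 Hecke algebras

For $\ell\in\Sigma$, let $f_\ell$ be the form given by Lemma 2.1(b) with $e=e_\ell$. Let $\mathcal S_\ell=\eta^{23}M_s$ be the space containing it. Its parameter $\lambda=s+11$ is odd.

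Let $\mathbb T_\ell$ be the ring generated by the $T_Q$, $Q\neq\ell$, acting on the reduction modulo $\ell^{e_\ell}$ of the lattice of forms in $\mathcal S_\ell$ with integer coefficients. It is a finite commutative ring.

Define operators $D_m$ on $\mathcal S_\ell$ by multiplicativity and
$$D_{Q^k}=T_{Q^k}-\chi(Q)Q^{\lambda-1}T_{Q^{k-1}}.$$
For $f\in\mathcal S_\ell$ put $b_f(m)=\psi(m)a_f(23m^2)$. By (2.3),
$$b_f(mm')=b_{f|D_m}(m')\qquad\text{if }(m,m')=(mm',6)=1.\tag{5.1}$$

### 5.2 Number fields

Fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$. Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_\ell$. By theorems of Deligne, Langlands and Carayol (see [Ca]), each newform $\Phi$ of weight $2\lambda$ on $\Gamma_0(6)$ has a representation
$$\rho_\Phi:\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)\to\mathrm{GL}_2(\mathcal O)$$
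with the following properties.

* It is unramified outside $6\ell$.
* For $Q\neq\ell$, the matrix $\rho_\Phi(\mathrm{Frob}_Q)$ has trace $a_\Phi(Q)$ and determinant $Q^{2\lambda-1}$. Complex conjugation has trace $0$.
* The inertia groups at $2$ and $3$ act unipotently.

Choose $N=N_\ell\ge e_\ell$ with the following property:

$(*)$ If an integer polynomial in the $T_Q$, $Q\ne\ell$, has all its eigenvalues on $\mathcal S_\ell$ in $\ell^N\mathcal O$, then it is zero in $\mathbb T_\ell$.

Such an $N$ exists because the $\mathcal O$-span of an eigenbasis is commensurable with the $\mathcal O$-span of the integral forms.

Let $K_\ell$ be the finite Galois extension of $\mathbb Q$ generated by the $\ell^N$-th roots of unity and the fields cut out by $\rho_\Phi\bmod\ell^N$, for all $\Phi$ attached to $\mathcal S_\ell$. When $\ell=23$, we also include the newform $\Phi_0$ of weight $20$ attached to the one-dimensional space $\eta M_{10}$.

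For $Q\ne\ell$, property $(*)$ and (2.2) give the following statements in $\mathbb T_\ell$.

* **(F1)** $T_Q$ depends only on the Frobenius class of $Q$ in $K_\ell$.
* **(F2)** If that class is trivial, then $Q=1$ and $T_Q=2$. Hence $D_{Q^k}=k+1-\chi(Q)k$.
* **(F3)** If that class is complex conjugation, then $Q=-1$ and $T_Q=0$. Hence $D_Q=\pm1$ and $D_{Q^{2t}}=1$.

**Lemma 5.1.** *Given any elements $\sigma_\ell\in\mathrm{Gal}(K_\ell/\mathbb Q)$, $\ell\in\Sigma$, there are infinitely many primes $Q$ whose Frobenius in $K_\ell$ is conjugate to $\sigma_\ell$ for every $\ell\in\Sigma$.*

*Proof.* A unipotent matrix modulo $\ell^N$ has $\ell$-power order. So the ramification indices of $2$ and $3$ in $K_\ell$ are powers of $\ell$. Also, $K_\ell$ is unramified outside $6\ell$.

Let $K'$ be the compositum of the fields $K_{\ell'}$ with $\ell'\ne\ell$. It is unramified at $\ell$, and its ramification indices at $2$ and $3$ are prime to $\ell$.

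Hence $K_\ell\cap K'$ is unramified at every finite prime, so it equals $\mathbb Q$ by Minkowski's theorem. The compositum of all the $K_\ell$ therefore has Galois group $\prod_\ell\mathrm{Gal}(K_\ell/\mathbb Q)$. Now apply Chebotarev's theorem. ∎

The prime $23$ needs separate treatment, because trivial Frobenius in $K_{23}$ forces $\chi(Q)=1$.

**Lemma 5.2.** *There are $\sigma\in\mathrm{Gal}(K_{23}/\mathbb Q)$, an even integer $P>0$ and an integer $u\not\equiv1\pmod{23}$ with the following property. If $Q\neq 23$ has Frobenius conjugate to $\sigma$, then:*

1. *$\chi(Q)=1$;*
2. *$b(mQ^P)\equiv u\,b(m)\pmod{23}$ for all $m$ coprime to $6Q$;*
3. *$D_{Q^{Pt}}=1+t\,(D_{Q^P}-1)$ in $\mathbb T_{23}$ for all $t\ge0$.*

*Proof.* Lemma 2.1(a) and $p(1)=1$ give
$$g_{23}\equiv\eta E_{10}=q^{1/24}(1-265q+\cdots)\pmod{23}.$$
The form $\eta E_{10}$ is an eigenform with $\lambda=10$. By (2.3), for $(m,6Q)=1$,
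$$b(mQ^k)\equiv\big(a_{\Phi_0}(Q^k)-Q^9a_{\Phi_0}(Q^{k-1})\big)\,b(m)\pmod{23}.\tag{5.2}$$
By (2.1),
$$a_{\Phi_0}(5)=265+5^9=23\cdot84930.$$
The Cayley–Hamilton theorem now shows that $\rho_{\Phi_0}(\mathrm{Frob}_5^2)$ is congruent modulo $23$ to the scalar $-5^{19}\equiv16$.

Let $\sigma=(\mathrm{Frob}_5^2)^{23^i}$, with $i$ so large that $\sigma$ has order prime to $23$. Let $P$ be $22$ times this order. Since $x^{23}=x$ in $\mathbb F_{23}$, any $Q$ with Frobenius $\sigma$ satisfies
$$Q\equiv5^2\equiv2,\qquad a_{\Phi_0}(Q^k)\equiv(k+1)16^k\pmod{23}.$$
This gives (1). As $2^9\equiv6$, (5.2) gives (2) with
$$u\equiv(P+1)16^P-6P\,16^{P-1}\equiv1+\tfrac58P\not\equiv1\pmod{23}.$$

For (3), let $\Phi$ be attached to $\mathcal S_{23}$, and let $B=\rho_\Phi(\mathrm{Frob}_Q)\bmod23^N$. Then $B^P=1$. So the characteristic polynomial of $B$ divides $\det(x^P-B^P)=(x^P-1)^2$.

By (2.2), the eigenvalues $y_k$ of $D_{Q^k}$ on $f_\Phi$ satisfy the linear recurrence whose characteristic polynomial is that of $B$. Therefore
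$$y_{k+2P}-2y_{k+P}+y_k\equiv0\pmod{23^N}\qquad(k\ge0).$$
Hence $y_{Pt}\equiv1+t(y_P-1)\pmod{23^N}$, and (3) follows from $(*)$. ∎

## 6. Proof of Theorem A

**Step 0: reduction to cusp forms.** Let $\Sigma^+=\{\ell\in\Sigma:\chi(\ell)=1\}$. For $Q\ne\ell$, the recurrence (2.2) is reversible over the finite ring $\mathbb T_\ell$, so it is purely periodic. (This periodicity is also used in [Y2].) We can therefore choose $k\ge1$ such that, for all $Q\in\Sigma^+$ and $\ell\in\Sigma$ with $Q\ne\ell$,
$$T_{Q^k}=1,\qquad T_{Q^{k-1}}=0,\qquad\text{and hence}\qquad D_{Q^k}=1\quad\text{in }\mathbb T_\ell .$$

Put $L=\prod_{Q\in\Sigma^+}Q^k$, and let $L_\ell$ be the $\ell$-part of $L$. Define additive maps
$$\Lambda_\ell:\mathbb T_\ell\to\mathbb Z/\ell^{e_\ell}\mathbb Z,\qquad\Lambda_\ell(T)=b_{f_\ell|T}(L_\ell).$$
For every $m$ we have $\left(\frac{-23L_\ell^2m^2}{\ell}\right)\ne1$. So Lemma 2.1(b) and (5.1) give
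$$b(L_\ell m)\equiv\Lambda_\ell(D_m)\pmod{\ell^{e_\ell}}\qquad\text{if }(m,6\ell)=1.\tag{6.1}$$
Since $D_{L/L_\ell}=1$ in $\mathbb T_\ell$, it follows that
$$b(Lm)\equiv\Lambda_\ell(D_m)\pmod{\ell^{e_\ell}}\qquad\text{for all }\ell\in\Sigma,\text{ if }(m,6M)=1.\tag{6.2}$$

By (6.1), each $\Lambda_\ell$ takes a unit value. For $\ell\in\Sigma^+$ this is Theorem B. For the other $\ell$ we have $\Lambda_\ell(1)=b(1)=1$.

**Step 1: a value coprime to $M$.** Let $\mathcal P_\ell$ be the set of primes $Q\nmid6M$ whose Frobenius is complex conjugation in every $K_{\ell'}$ with $\ell'\ne\ell$.

By (F1) and Lemma 5.1, every monomial in the generators of $\mathbb T_\ell$ equals a product $T_{Q_1}\cdots T_{Q_n}$ with *distinct* $Q_i\in\mathcal P_\ell$. The $Q_i$ can be chosen outside any given finite set. Moreover $T_Q-D_Q$ is an integer. So $\mathbb T_\ell$ is spanned additively by the $D_m$, where $m$ runs over the squarefree products of such primes, including $m=1$.

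We can therefore choose pairwise coprime integers $n_\ell$, each a squarefree product of primes in $\mathcal P_\ell$, such that $\Lambda_\ell(D_{n_\ell})$ is a unit. Put $m_1=\prod_{\ell\in\Sigma}n_\ell$. By (F3), $D_{m_1}=\pm D_{n_\ell}$ in $\mathbb T_\ell$. By (6.2),
$$\gcd\big(b(Lm_1),M\big)=1 .$$
Given the target residue $r$, put $r'=\psi(Lm_1)\,r$. Write $M=23^{e}M'$, where $e=e_{23}$.

**Step 2: adjusting modulo $23^e$.** By Lemma 5.1, choose $Q\nmid6Mm_1$ whose Frobenius in $K_{23}$ is the element $\sigma$ of Lemma 5.2, and whose Frobenius in every other $K_\ell$ is trivial.

Since $\chi(Q)=1$, (F2) and (6.2) give $b(Lm_1Q^{Pt})\equiv b(Lm_1)\pmod{M'}$ for all $t\geq 0$. By Lemma 5.2(3),
$$b(Lm_1Q^{Pt})\equiv b(Lm_1)+t\,\big(b(Lm_1Q^P)-b(Lm_1)\big)\pmod{23^e}.$$
By Lemma 5.2(2), the coefficient of $t$ is congruent to $(u-1)b(Lm_1)$ modulo $23$, so it is a unit. For a suitable $t$, the integer $m_2=m_1Q^{Pt}$ therefore satisfies
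$$b(Lm_2)\equiv r'\pmod{23^e},\qquad\gcd\big(b(Lm_2),M'\big)=1 .$$

**Step 3: adjusting modulo $M'$.** Here we use a device of Bruinier and Ono [BO]. By Lemma 5.1, choose a prime $Q\nmid6Mm_2$ whose Frobenius is complex conjugation in $K_{23}$ and trivial in every other $K_\ell$.

Then $Q\equiv-1\pmod{23}$, so $\chi(Q)=-1$. By (F2), (F3) and (6.2),
$$b(Lm_2Q^{2t})\equiv r'\pmod{23^e},\qquad b(Lm_2Q^{2t})\equiv(4t+1)\,b(Lm_2)\pmod{M'} .$$
As $4b(Lm_2)$ is a unit modulo $M'$, there is a $t\geq 0$ such that $m_3=m_2Q^{2t}$ satisfies $b(Lm_3)\equiv r'\pmod M$.

The quotient $m_3/m_1$ is a square, so $\psi(Lm_3)=\psi(Lm_1)$. Hence
$$p\Big(\frac{23(Lm_3)^2+1}{24}\Big)=\psi(Lm_3)\,b(Lm_3)\equiv r\pmod M .$$

**Step 4: counting.** Let $E$ be the compositum of $\mathbb Q(\sqrt3)$ and all the $K_\ell$, and put $\kappa=1/[E:\mathbb Q]$. Let $n$ be a squarefree product of primes $Q\nmid6Mm_3$ that split completely in $E$.

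Each such $Q$ has $\psi(Q)=\chi(Q)=1$. By (F2), $D_n=1$ in every $\mathbb T_\ell$. So (6.2) gives
$$p\Big(\frac{23(Lm_3n)^2+1}{24}\Big)\equiv r\pmod M .$$
These primes have density $\kappa$. By Chebotarev's theorem and Wirsing's mean value theorem [Wi], the number of such $n\le Y$ is $\gg Y/(\log Y)^{1-\kappa}$. Since $Lm_3$ is fixed, Theorem A follows. ∎
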